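\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inv}{^{-1}}
\newcommand{\Mmax}{M_{\mathrm{max}}}
\newcommand{\Ms}{M_{\sharp}}
\newcommand{\T}{(T(t))_{t\ge0}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp decay under arbitrary resolvent growth]{Sharp decay of operator semigroups on Hilbert spaces under arbitrary resolvent growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

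\begin{abstract}
We determine the rate of decay which an arbitrary non-decreasing resolvent bound forces on the classical orbits of a bounded $C_0$-semigroup on a Hilbert space. Up to a constant factor it is the rate previously known for normal semigroups. This answers a question of Rozendaal, Seifert and Stahn (Adv.\ Math., vol.\ 346, pp.\ 359--388, 2019) and extends their main theorem to resolvent bounds without positive increase. For unbounded resolvent growth we also find the best asymptotic constant, which is $e^{\pi/2}K^4$ for semigroups bounded by $K$. When the resolvent is singular at zero the analogous rate holds for contraction semigroups. For general bounded semigroups it holds up to a power less than one of the iterated logarithm $\log^*t$, and we show that no single such power suffices. As an application we obtain two-sided energy estimates for a wave equation with viscoelastic boundary damping.
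\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many damped wave equations can be written as an abstract Cauchy problem
\begin{equation}\label{eq:ACP}
\dot z(t)=Az(t),\quad t\ge0,\qquad z(0)=x,
\end{equation}
in which $A$ generates a bounded $C_0$-semigroup $\T$ on a complex Hilbert space $X$ and has no spectrum on the imaginary axis. The uniform rate at which classical solutions of \eqref{eq:ACP} lose energy is then governed by $\|T(t)A\inv\|$. What one can usually prove directly, however, is a resolvent estimate
\begin{equation}\label{eq:res}
\|R(is,A)\|\le M(|s|),\quad s\in\RR,
\end{equation}
with $M\colon\RR_+\to(0,\infty)$ continuous and non-decreasing. The problem is to convert \eqref{eq:res} into a rate of decay without losing anything.

Batty and Duyckaerts \cite{BD} found a conversion which works on every Banach space. It involves a logarithmic correction of $M$, which in that generality is unavoidable \cite{BT,DS}. On Hilbert spaces the uncorrected estimate $\|T(t)A\inv\|=O(1/M\inv(t))$ was proved by Borichev and Tomilov \cite{BT} for powers, by Batty, Chill and Tomilov \cite{BCT} for certain regularly varying functions, and by Rozendaal, Seifert and Stahn \cite[Theorem~3.2]{RSS} for all $M$ of \emph{positive increase}. We refer to \cite{CST} for a survey.

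Without positive increase this estimate fails in general, and the relevant function turns out to be
\begin{equation}\label{eq:Mmax}
\Mmax(R)=\max_{1\le s\le R}M(s)\log\frac Rs,\quad R\ge1.
\end{equation}
Indeed, $\|T(t)A\inv\|\sim1/\Mmax\inv(t)$ if the semigroup is normal and $M$ is unbounded and minimal in \eqref{eq:res}; see \cite[Theorem~4.4]{RSS}. In the discussion following that theorem it is left open whether
\begin{equation}\label{eq:question}
\|T(t)A\inv\|=O\big(1/\Mmax\inv(t)\big),\quad t\to\infty,
\end{equation}
holds for every bounded semigroup on a Hilbert space. To our knowledge the best result in this direction is still \cite[Theorem~4.1]{RSS}, which for $M(s)=(\log s)^\alpha$ misses \eqref{eq:question} by a power of $t$.

In this paper we prove \eqref{eq:question} for all $M$, and we identify the best constant in it. To do so we need a second function,
\begin{equation}\label{eq:Msharp}
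\Ms(R)=\max_{1\le s\le R}M(s)\Big(\frac\pi2+\log\frac Rs\Big),\quad R\ge1.
\end{equation}
The following theorem collects our results for a singularity at infinity.

\begin{thm}\label{thm:intro}
Let $A$ generate a $C_0$-semigroup $\T$ on a Hilbert space, with $K=\sup_{t\ge0}\|T(t)\|<\infty$ and $\sigma(A)\cap i\RR=\emptyset$. Let $M\colon\RR_+\to(0,\infty)$ be any continuous non-decreasing function satisfying \eqref{eq:res}. Then
\begin{equation}\label{eq:main}
\|T(t)A\inv\|\le\frac{C\max\{1,M(0)\}}{\Mmax\inv(t)},\quad t\ge0,
\end{equation}
where $C$ depends only on $K$. If $M$ is unbounded, then
\begin{equation}\label{eq:sharp}
\|T(t)A\inv\|\le\frac{K^4+o(1)}{\Ms\inv(t)}\le\frac{e^{\pi/2}K^4+o(1)}{\Mmax\inv(t)},\quad t\to\infty.
\end{equation}
For no value of $K\ge1$ can either constant in \eqref{eq:sharp} be lowered. Moreover, for every unbounded $M$ there is a contraction semigroup satisfying \eqref{eq:res} for which $\limsup_{t\to\infty}\Ms\inv(t)\|T(t)A\inv\|=1$.
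\end{thm}

If $M$ has positive increase then $\Mmax\inv(t)\asymp M\inv(t)$, so \eqref{eq:main} contains \cite[Theorem~3.2]{RSS}. The constants in \eqref{eq:sharp} appear to be new even for powers. Observe that no constant multiplies $t$ in these estimates. This matters, because for slowly growing $M$ such a constant would change the order of decay.

For constant $M$ the estimate \eqref{eq:main} is known. Building on work of Helffer and Sj\"ostrand \cite{HS10}, Wei \cite[Theorem~1.3]{Wei} proved that $\|T(t)\|\le e^{\pi/2-t/M}$ for contraction semigroups, and this was extended to general semigroups in \cite{HS21}. Our approach is to run Wei's argument, with his weight function, at each frequency separately. We decompose an orbit by a short-time Fourier transform and give each piece the weight suited to its frequency. The interaction between different frequencies is controlled by a change of window, as in time-frequency analysis \cite[Chapter~11]{Gro}, followed by Gronwall's inequality. In contrast to \cite{RSS} we take no high powers of the resolvent.

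The paper is organised as follows. Section~\ref{sec:functions} contains elementary facts about $\Mmax$ and $\Ms$. In Section~\ref{sec:decay} we prove \eqref{eq:main} and \eqref{eq:sharp}, and we then treat resolvents which are singular at zero. There the analogue of \eqref{eq:question} is true for contraction semigroups but false, by a very small margin, for bounded ones. Section~\ref{sec:sharp} establishes the optimality statements in Theorem~\ref{thm:intro}, and Section~\ref{sec:wave} gives an application to a damped wave equation.

All spaces are complex. We write $\RR_+=[0,\infty)$, $R(z,A)=(z-A)\inv$ and $\F h(s)=\int_\RR e^{-ist}h(t)\dd t$. The relation $f\sim g$ means that $f/g\to1$, and $f\asymp g$ means that $f=O(g)$ and $g=O(f)$. Unless we say otherwise, $C$ denotes a constant which depends only on $K$ and may change from line to line, and $x\lesssim y$ means $x\le Cy$.

\section{Two rate functions}\label{sec:functions}

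Let $M\colon[1,\infty)\to(0,\infty)$ be continuous and non-decreasing. The functions $\Mmax$ and $\Ms$ are continuous, strictly increasing and unbounded. They therefore have inverses, defined on $\RR_+$ and on $[\frac\pi2M(1),\infty)$ respectively.

\begin{lem}\label{lem:rates}
We have
\begin{equation}\label{eq:sup}
\frac1{\Mmax\inv(t)}=\sup_{s\ge1}\frac{e^{-t/M(s)}}s,\quad t\ge0,
\end{equation}
and $e^{-\pi/2}\Mmax\inv(t)\le\Ms\inv(t)\le\Mmax\inv(t)$ for $t\ge\frac\pi2M(1)$. If $M$ is unbounded, then $\log\Mmax\inv(t)=o(t)$ as $t\to\infty$.
\end{lem}

\begin{proof}
For $R\ge1$, the supremum in \eqref{eq:sup} is at most $1/R$ precisely when $\Mmax(R)\le t$. This gives \eqref{eq:sup}. The other claims follow from
\begin{equation}\label{eq:chain}
\tfrac12M(R^{1/2})\log R\le\Mmax(R)\le\Ms(R)\le\Mmax(e^{\pi/2}R).\qedhere
\end{equation}
\end{proof}

Positive increase means that $M(\lambda s)\ge c\lambda^\alpha M(s)$ for some $c,\alpha>0$ and all $\lambda,s\ge1$. In this case $M(s/e)\le\Mmax(s)\le M(s)/(ce\alpha)$ for $s\ge e$, and hence $\Mmax\inv(t)\asymp M\inv(t)$ by \cite[Proposition~2.2]{RSS}.

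The next lemma locates the frequency which is critical at time $t$. It will be needed only in Section~\ref{sec:sharp}.

\begin{lem}\label{lem:critical}
Let $M$ be unbounded. For large $t$ let $R=\Ms\inv(t)$, choose $S=S(t)\in[1,R]$ such that
\begin{equation}\label{eq:critical}
\frac t{M(S)}=\frac\pi2+\log\frac RS,
\end{equation}
and put $\beta(t)=t/(SM(S)^2)$. Then $S(t)\to\infty$ and $\liminf_{t\to\infty}\beta(t)=0$. If $\log s=O(M(s))$, then $\beta(t)\to0$.
\end{lem}

\begin{proof}
Put $h(t)=\log\Ms\inv(t)$. Since $h(t)=o(t)$, \eqref{eq:critical} shows that $M(S)\to\infty$, so $S\to\infty$. It also shows that $\beta(t)\le(\pi/2+h(t))^2/(tS)$. If $\log s=O(M(s))$ then $h(t)^2=O(t)$ by \eqref{eq:chain}, and so $\beta(t)\to0$.

In general, if $S(t)\ge t$ for arbitrarily large $t$ then $\beta(t)\le M(S)^{-2}\to0$ along these values. Suppose instead that $S(t)<t$ for all large $t$. By Lemma~\ref{lem:rates} we have $h(t)\le\log s+t/M(s)$ for all $s\ge1$. Taking $s=S(2t)$ and using \eqref{eq:critical} gives
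\[
h(t)\le\tfrac12\big(h(2t)+\log(2t)+\tfrac\pi2\big).
\]
We iterate this inequality. Since $2^{-n}h(2^nt)\to0$ as $n\to\infty$, we obtain $h(t)=O(\log t)$, and again $\beta(t)\to0$.
\end{proof}

\section{Optimal decay for arbitrary resolvent growth}\label{sec:decay}

Throughout this section $A$ generates a bounded $C_0$-semigroup $\T$ on a Hilbert space $X$, and $K=\sup_{t\ge0}\|T(t)\|$. We put
\[
d(s)=\inf\{\|(is-A)y\|:y\in D(A),\ \|y\|=1\},\quad s\in\RR,
\]
so that $d(s)=\|R(is,A)\|\inv$ whenever $is\notin\sigma(A)$.

\subsection{A frequency-dependent estimate}

We start from a perturbed form of Wei's inequality. For $L=0$ and $K=1$ both the statement and the proof are essentially those of \cite[Theorem~1.3]{Wei}.

\begin{lem}\label{lem:Wei}
Let $\rho>0$, $L\ge0$ and $s\in\RR$ be such that $d(\sigma)\ge\rho-L|\sigma-s|$ for all $\sigma\in\RR$. Let $m(\tau)=\max\{1,e^{\rho\tau-\pi/2}\}$ and $0<\delta\le1/\rho$. Then for $t\ge0$, $z\in D(A)$ and $z_1=\delta(is-A)z$ we have
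\[
m(t)^2\|T(t)z\|^2\le K^4\|z\|^2+\frac{CL}\delta\int_0^tm(\tau)^2\big(\|T(\tau)z\|^2+\|T(\tau)z_1\|^2\big)\dd\tau.
\]
\end{lem}

\begin{proof}
Let $a=\pi/(4\rho)$. We may assume that $t\ge2a$, since otherwise $m(t)=1$. Define a continuous function $\chi$, vanishing on $(-\infty,0]$, by
\begin{equation}\label{eq:chi}
\chi(\tau)=\begin{cases}
\sin(\rho\tau),&0\le\tau\le a,\\
2^{-1/2}e^{\rho(\tau-a)},&a\le\tau\le t-a,\\
m(t)\cos(\rho(t-\tau)),&t-a\le\tau\le t,\\
m(t)e^{-\rho(\tau-t)},&\tau\ge t.
\end{cases}
\end{equation}
Let $v(\tau)=\chi(\tau)T(\tau)z$, extended by zero to $\RR$. Then $v$, $v'$ and $Av$ lie in $L^1\cap L^2$, and $v'-Av=\chi'T(\cdot)z$. Our hypothesis implies that $d(\sigma)^2\ge\rho^2-2\rho L|\sigma-s|$. We apply this to the vectors $\F v(\sigma)$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
\int_0^\infty(\chi'^2-\rho^2\chi^2)(\tau)\|T(\tau)z\|^2\dd\tau\ge-2\rho L\|v\|_{L^2}\|v'-isv\|_{L^2}.
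\]
The function $\chi'^2-\rho^2\chi^2$ equals $\rho^2\cos(2\rho\tau)\ge0$ on $(0,a)$, where its integral is $\rho/2$. It equals $-m(t)^2\rho^2\cos(2\rho(t-\tau))\le0$ on $(t-a,t)$, where its integral is $-m(t)^2\rho/2$. Elsewhere it vanishes. On the first interval $\|T(\tau)z\|\le K\|z\|$, and on the second $\|T(\tau)z\|\ge K\inv\|T(t)z\|$. Hence
\begin{equation}\label{eq:Wei}
m(t)^2\|T(t)z\|^2\le K^4\|z\|^2+4K^2L\|v\|_{L^2}\|v'-isv\|_{L^2}.
\end{equation}

On $[0,t]$ we have $\chi\le2m$ and $|\chi'|\le2\rho m$. On $(t,\infty)$ we have $|\chi'|=\rho\chi$, and for every $y\in X$
\[
\int_t^\infty\chi(\tau)^2\|T(\tau)y\|^2\dd\tau\le\frac{K^2}{2\rho}m(t)^2\|T(t)y\|^2\lesssim\int_{t-a}^tm(\tau)^2\|T(\tau)y\|^2\dd\tau.
\]
Let $J$ be the integral in the statement of the lemma. Since $v'-isv=\chi'T(\cdot)z-\delta\inv\chi T(\cdot)z_1$ and $\rho\le\delta\inv$, we find that $\|v\|_{L^2}\lesssim J^{1/2}$ and $\|v'-isv\|_{L^2}\lesssim\delta\inv J^{1/2}$. Inserting these bounds in \eqref{eq:Wei} completes the proof.
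\end{proof}

We shall apply the lemma to vectors $z$ which are concentrated near the frequency $s$. Fix once and for all a real function $\varphi\in C_c^\infty(0,1)$ with $\varphi(1-\tau)=\varphi(\tau)$ and $\|\varphi\|_{L^2}=1$. Given $\delta>0$, let
\[
V_k(s)x=\frac1{\sqrt{2\pi\delta}}\int_0^\delta\varphi^{(k)}(\tau/\delta)e^{-is\tau}T(\tau)x\dd\tau,\quad x\in X,\ s\in\RR,\ k\ge0.
\]
These operators commute with each other and with the semigroup. They map $X$ into $D(A)$, and integration by parts gives
\begin{equation}\label{eq:ladder}
\delta(is-A)V_k(s)=V_{k+1}(s).
\end{equation}

\begin{lem}\label{lem:window}
For $x,y\in X$, $s\in\RR$ and $k\in\{0,1,2\}$ we have
\begin{gather}
\int_\RR\|V_k(\sigma)x\|^2\dd\sigma\le K^2\|\varphi^{(k)}\|_{L^2}^2\|x\|^2,\qquad\int_\RR\|V_0(\sigma)^*y\|^2\dd\sigma\le K^2\|y\|^2,\label{eq:Bessel}\\
\langle T(\delta)x,y\rangle=\int_\RR e^{i\sigma\delta}\langle V_0(\sigma)x,V_0(\sigma)^*y\rangle\dd\sigma,\label{eq:reproduce}\\
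\|T(\delta)V_k(s)x\|\lesssim\int_\RR\frac{\delta\,\|V_0(\sigma)x\|}{(1+\delta|s-\sigma|)^4}\dd\sigma.\label{eq:change}
\end{gather}
\end{lem}

\begin{proof}
Plancherel's theorem gives \eqref{eq:Bessel}. In particular $\sigma\mapsto\langle V_0(\sigma)^2x,y\rangle$ is integrable. It is the Fourier transform of the continuous, compactly supported function $\tau\mapsto(2\pi)\inv(\varphi*\varphi)(\tau/\delta)\langle T(\tau)x,y\rangle$. As $(\varphi*\varphi)(1)=1$, Fourier inversion at $\tau=\delta$ gives \eqref{eq:reproduce}. By \eqref{eq:ladder},
\[
i\delta(s-\sigma)V_k(s)V_j(\sigma)=V_{k+1}(s)V_j(\sigma)-V_k(s)V_{j+1}(\sigma)
\]
for all $j,k\ge0$. We use this four times, together with the bound $\|V_j(s)\|\lesssim\delta^{1/2}$ for $j\le6$, and obtain $\|V_k(s)V_0(\sigma)\|\lesssim\delta(1+\delta|s-\sigma|)^{-4}$ for $k\le2$. Now \eqref{eq:change} follows from \eqref{eq:reproduce} with $V_k(s)x$ in place of $x$.
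\end{proof}

All of our decay estimates will be deduced from the next result.

\begin{prp}\label{prp:key}
Let $t,\delta>0$ and $\ep\in(0,1]$. Let $w\colon\RR\to[1,\infty)$ be continuous, put $\rho(s)=t\inv(\pi/2+\log w(s))$, and let $B$ be a bounded operator commuting with $\T$. Suppose that for all $s,\sigma\in\RR$ and $y\in D(A^2)$ the following hold:
\begin{enumerate}[{\rm(i)}]
\item $w(s)\le w(\sigma)(1+\delta|s-\sigma|)^2$ and $\delta\rho(s)\le\ep$;
\item if $w(s)>1$, then $t\,d(\sigma)\ge t\rho(s)-\ep\delta|\sigma-s|$;
\item $\|By\|\le w(s)\big(\|y\|+\ep\delta\|(is-A)y\|+\ep\delta^2\|(is-A)^2y\|\big)$.
\end{enumerate}
Then $\|T(t)B\|\le K^4+C\ep$.
\end{prp}

\begin{proof}
By (i), $w$ is bounded and $\delta\le t$. For $0\le\tau\le t$ let $m(\tau,s)=\max\{1,e^{\rho(s)\tau-\pi/2}\}$. Then $m(t,s)=w(s)$, and $m(\tau,s)=1$ for $\tau\le\delta$. For $\delta\le\tau\le t$, condition (i) gives
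\begin{equation}\label{eq:moderate}
m(\tau,s)\le e^\ep m(\tau-\delta,\sigma)(1+\delta|s-\sigma|)^2.
\end{equation}
Fix a unit vector $x$ and consider the bounded functions
\[
E_k(\tau)=\int_\RR m(\tau,s)^2\|T(\tau)V_k(s)x\|^2\dd s,\quad0\le\tau\le t,\ k=0,1,2.
\]
For $\tau\ge\delta$ we apply \eqref{eq:change} to $T(\tau-\delta)x$ and use \eqref{eq:moderate} to get
\[
m(\tau,s)\|T(\tau)V_k(s)x\|\lesssim\int_\RR\frac{\delta\,m(\tau-\delta,\sigma)\|T(\tau-\delta)V_0(\sigma)x\|}{(1+\delta|s-\sigma|)^2}\dd\sigma.
\]
By Young's inequality and \eqref{eq:Bessel} it follows that
\begin{equation}\label{eq:Ek}
E_k(\tau)\lesssim E_0(\tau-\delta)\quad(\delta\le\tau\le t),\qquad E_k(\tau)\lesssim1\quad(0\le\tau\le\delta).
\end{equation}

If $w(s)>1$, then by (i) and (ii) we may apply Lemma~\ref{lem:Wei} at any time $\tau\le t$ with $\rho=\rho(s)$, $L=\ep\delta/t$ and $z=V_0(s)x$. Here $z_1=V_1(s)x$ by \eqref{eq:ladder}. If $w(s)=1$, then $m(\cdot,s)=1$ on $[0,t]$ and the resulting inequality holds trivially. Integrating over $s$ and using \eqref{eq:Bessel} and \eqref{eq:Ek}, we obtain
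\[
E_0(\tau)\le K^6+\frac{C\ep}t\int_0^\tau(E_0+E_1)\le K^6+C\ep+\frac{C\ep}t\int_0^\tau E_0,\quad0\le\tau\le t.
\]
Gronwall's inequality gives $E_0^{1/2}\le K^3+C\ep$ on $[0,t]$, and then $E_1,E_2\lesssim1$ by \eqref{eq:Ek}.

Finally, we use \eqref{eq:reproduce} and \eqref{eq:Bessel}, followed by (iii), \eqref{eq:ladder} and the bound $w(s)\le e^\ep m(t-\delta,s)$. This yields
\begin{align*}
\|T(t)Bx\|&\le K\Big(\int_\RR\|BT(t-\delta)V_0(s)x\|^2\dd s\Big)^{1/2}\\
&\le Ke^\ep\big(E_0^{1/2}+\ep E_1^{1/2}+\ep E_2^{1/2}\big)(t-\delta)\le K^4+C\ep.\qedhere
\end{align*}
\end{proof}

When the value of the constant is unimportant the following form is more convenient.

\begin{cor}\label{cor:key}
Let $t,\delta>0$, let $f\colon\RR\to(0,\infty)$, and let $B$ be a bounded operator commuting with $\T$. Suppose that for all $s,\sigma\in\RR$ and $y\in D(A^2)$ we have
\begin{gather*}
f(s)\le f(\sigma)\big(1+\tfrac\delta2|s-\sigma|\big)^2,\qquad\max\{\tfrac\pi2,\log f(s)\}\le t/\delta,\\
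\log f(s)\le t\,d(s),\qquad\|By\|\le f(s)\sum_{k=0}^2\delta^k\|(is-A)^ky\|.
\end{gather*}
Then $\|T(t)B\|\lesssim1$.
\end{cor}

\begin{proof}
The function $\log f$ is Lipschitz with constant $\delta$. Hence Proposition~\ref{prp:key} applies to $e^{-\pi/2}B$ with $\ep=1$ and $w=\max\{1,e^{-\pi/2}f\}$.
\end{proof}

\subsection{Singularity at infinity}

We can now prove the upper bounds in Theorem~\ref{thm:intro}.

\begin{thm}\label{thm:inf}
Suppose that $\sigma(A)\cap i\RR=\emptyset$ and that $M\colon\RR_+\to(0,\infty)$ is a continuous non-decreasing function satisfying \eqref{eq:res}. Then \eqref{eq:main} holds. If $M$ is unbounded, then so does \eqref{eq:sharp}.
\end{thm}

\begin{proof}
For $\mu\ge M(0)$ let $g_\mu(s)=\min\{\mu,|s|\inv\}$. Then
\begin{equation}\label{eq:g}
g_\mu(s)\le g_\mu(\sigma)(1+\mu|s-\sigma|),\quad s,\sigma\in\RR.
\end{equation}
Since $\|A\inv\|\le\mu$ and $isA\inv y=y+A\inv(is-A)y$, we also have
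\begin{equation}\label{eq:Ainv}
\|A\inv y\|\le g_\mu(s)\big(\|y\|+\mu\|(is-A)y\|\big),\quad s\in\RR,\ y\in D(A).
\end{equation}

Let $\delta=M(0)$, $b=\max\{1,\delta\}/\Mmax\inv(t)$ and $f=g_\delta/b$. By \eqref{eq:sup} and the monotonicity of $M$,
\[
\log f(s)\le\frac t{M(|s|)}\le\min\Big\{t\,d(s),\frac t\delta\Big\},\quad s\in\RR.
\]
If $t\ge\pi\delta/2$, then Corollary~\ref{cor:key} applies to $B=b\inv A\inv$ and gives \eqref{eq:main}. If $t<\pi\delta/2$, then $\delta/b=f(0)\le e^{\pi/2}$, and \eqref{eq:main} follows from $\|T(t)A\inv\|\le K\delta$.

Now let $M$ be unbounded. Fix $\ep\in(0,1]$ and put $\mu=\max\{1,M(0)\}$ and $\delta=2\mu/\ep$. For large $t$ let
\[
R=\Ms\inv(t),\qquad w=\max\{1,(R-1)g_\mu\},\qquad B=(R-1)A\inv.
\]
We verify the hypotheses of Proposition~\ref{prp:key}. Condition (iii) follows from \eqref{eq:Ainv}. Condition (i) holds for large $t$ by \eqref{eq:g} and because $\log R=o(t)$. Next, for large $t$,
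\begin{equation}\label{eq:dlower}
t\,d(\sigma)\ge\frac\pi2+\log(Rg_\mu(\sigma)),\quad|\sigma|\le R.
\end{equation}
For $|\sigma|\ge1$ this comes from the definition of $\Ms$, and for $|\sigma|<1$ from $d(\sigma)\ge1/M(1)$ and $\log R=o(t)$. Suppose that $w(s)>1$, so that $|s|<R-1$. If $|\sigma|\le R$, then (ii) follows from \eqref{eq:dlower} and \eqref{eq:g}. If $|\sigma|>R$, we compare $g_\mu(|s|)$ with $g_\mu(R-1)$ by means of \eqref{eq:g} and find that
\[
t\rho(s)\le\frac\pi2+\mu(R-1-|s|)\le2\mu(R-|s|)\le\ep\delta|\sigma-s|,
\]
so (ii) holds in this case too. Thus $(R-1)\|T(t)A\inv\|\le K^4+C\ep$ for all large $t$. As $\ep$ is arbitrary and $R\to\infty$, the first inequality in \eqref{eq:sharp} follows. The second follows from Lemma~\ref{lem:rates}.
\end{proof}

\begin{ex}
(a) Let $M(s)=(\log s)^\alpha$ for large $s$, where $\alpha>0$, and let $c_\alpha=\alpha^{-\alpha}(1+\alpha)^{1+\alpha}$. Then $\Mmax(s)=c_\alpha\inv(\log s)^{1+\alpha}$ for large $s$, so
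\[
\|T(t)A\inv\|=O\big(\exp\big(-(c_\alpha t)^{1/(1+\alpha)}\big)\big),\quad t\to\infty.
\]
The estimate in \cite[Example~4.3]{RSS} has an additional factor $t^{3/(2+2\alpha)}$, whose necessity is left open in \cite[Example~4.5]{RSS}.

(b) Let $M(s)=s^\alpha$ for large $s$. Then $\Ms(s)=b_\alpha s^\alpha$ for large $s$, where $b_\alpha=\pi/2$ if $\alpha\ge2/\pi$ and $b_\alpha=\alpha\inv e^{\alpha\pi/2-1}$ if $0<\alpha<2/\pi$. For contraction semigroups the Borichev--Tomilov theorem therefore takes the form
\[
\limsup_{t\to\infty}t^{1/\alpha}\|T(t)A\inv\|\le b_\alpha^{1/\alpha}.
\]
By Theorem~\ref{thm:contr} below, equality is possible for every $\alpha>0$.
\end{ex}

\subsection{Singularity at zero, or at zero and infinity}

We now assume that $\sigma(A)\cap i\RR=\{0\}$ and that $M\colon[1,\infty)\to(0,\infty)$ is a continuous non-decreasing function with $\|R(is\inv,A)\|\le M(|s|)$ for $|s|\ge1$. We study $T(t)AR(1,A)^p$ in the two cases
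\begin{equation}\label{eq:cases}
\begin{aligned}
p&=1\quad\text{and}\quad\sup\nolimits_{|s|\ge1}\|R(is,A)\|<\infty,\\
p&=2\quad\text{and}\quad\|R(is,A)\|\le M(|s|)\ \text{ for }|s|\ge1.
\end{aligned}
\end{equation}
If $M$ has positive increase, the norm of this operator is $O(1/M\inv(t))$ by \cite[Theorems~3.6 and~3.9]{RSS}. For general $M$ a new phenomenon appears. Let $a_0=1$ and $a_j=\exp(a_{j-1})$ for $j\ge1$, and let $\log^*t$ be the least $j$ such that $a_j\ge t$. This function grows more slowly than any fixed iterate of the logarithm.

\begin{thm}\label{thm:zero}
There exists $\gamma\in[0,1)$, depending only on $K$, such that in both cases of \eqref{eq:cases}
\[
\|T(t)AR(1,A)^p\|=O\bigg(\frac{(\log^*t)^\gamma}{\Mmax\inv(t)}\bigg),\quad t\to\infty.
\]
For contraction semigroups one may take $\gamma=0$.
\end{thm}

\begin{proof}
Put $B=AR(1,A)^p$, $h(s)=\min\{|s|,|s|^{1-p}\}$ and $b=4e/\Mmax\inv(t)$. Since $0\in\sigma(A)$ we have $M(s)\ge s$. Hence \eqref{eq:sup} shows that, for large $t$,
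\begin{equation}\label{eq:b}
4/t\le b<1\qquad\text{and}\qquad h(s)\le be^{t\,d(s)},\quad s\in\RR.
\end{equation}
(For $p=1$ and $|s|\ge1$ the last inequality follows from the first.) Let $S_j=ba_j^2$ and let $n$ be the least index with $S_n\ge1$. Then $1\le n\le\log^*t$ and $S_j\ge e^2S_{j-1}$. Put $P_{-1}=0$, $P_n=I$ and $P_j=S_jR(S_j,A)$ for $0\le j<n$, so that $\|P_j\|\le K$. Finally, let
\[
U_j=P_j(I-P_{j-1}),\quad0\le j\le n.
\]

We first show that
\begin{equation}\label{eq:band}
\|T(t)BU_j\|\lesssim b,\quad0\le j\le n.
\end{equation}
For $j=0$ this holds because $\|AP_0\|\lesssim S_0=b$. For $j\ge1$ we use Corollary~\ref{cor:key} with
\[
\delta=2(bS_{j-1})^{-1/2}\ge2,\qquad f(s)=\max\big\{1,\,b\inv\min\{s^2/S_{j-1},\,S_j,\,h(s)\}\big\}.
\]
The inner minimum equals $s^2/S_{j-1}$ for $|s|\le S_{j-1}$ and $\min\{S_j,h(s)\}$ otherwise. It follows that $f^{1/2}$ is Lipschitz with constant $\delta/2$. As $f\ge1$, this gives the first hypothesis of the corollary. The second holds because
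\[
t/\delta=\tfrac12tba_{j-1}\ge2a_{j-1}=\log(S_j/b),
\]
and the third holds by \eqref{eq:b}. For the fourth, note that $I-P_{j-1}=-AR(S_{j-1},A)$, so that for $y\in D(A^2)$
\[
\|BU_jy\|\lesssim\min\big\{\|A^2y\|/S_{j-1},\ S_j\|y\|,\ \|Ay\|,\ \|R(1,A)^{p-1}y\|\big\}.
\]
Let $\Sigma=\sum_{k=0}^2\delta^k\|(is-A)^ky\|$. If $|s|\le1/\delta$, then $\|A^2y\|\le4\delta^{-2}\Sigma=bS_{j-1}\Sigma$. If $|s|>1/\delta$, then $\|A^ky\|\le(2|s|)^k\Sigma$ for $k\le2$, and $\|R(1,A)y\|\lesssim\Sigma/|s|$ because $(is-1)R(1,A)y=R(1,A)(is-A)y-y$. In either case $\|BU_jy\|\lesssim bf(s)\Sigma$, and \eqref{eq:band} follows.

Next we put the pieces together. The resolvent identity gives $P_j-P_{j-1}=c_jU_j$, where $c_0=c_n=1$ and $c_j=1-S_{j-1}/S_j$ otherwise. For $\theta\in[0,1]$ let $Z_\theta=P_{j-1}+\theta c_jU_j$. Then
\[
Z_\theta=P_j\big(I-(1-\theta)c_j(I-P_{j-1})\big),\qquad I-Z_\theta=(I-P_{j-1})(I-\theta c_jP_j).
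\]
Let $q$ be the polynomial with $q(0)=0$ and $q'(\zeta)=30\zeta^2(1-\zeta)^2$, so that $q(1)=1$. Then
\[
q(P_j)-q(P_{j-1})=c_jU_j\int_0^1q'(Z_\theta)\dd\theta=U_j^3Q_j,
\]
where $Q_j$ is a polynomial in $P_j$ and $P_{j-1}$ with $\|Q_j\|\lesssim1$. Summing over $j$ gives
\[
T(t)B=\sum_{j=0}^nU_j\big(Q_jT(t)BU_j\big)U_j.
\]
Let $\alpha(m)$ be the least constant such that $\|\sum_jU_jx_j\|^2\le\alpha(m)\sum_j\|x_j\|^2$ whenever $j$ runs over at most $m$ consecutive indices, and define $\alpha_*(m)$ in the same way with $U_j^*$ in place of $U_j$. By \eqref{eq:band},
\[
\|T(t)B\|\lesssim b\,\alpha(n+1)^{1/2}\alpha_*(n+1)^{1/2}.
\]
It remains to show that $\alpha(m)\lesssim m^\gamma$. The same bound for $\alpha_*$ then follows by passing to the adjoint semigroup.

If $K=1$, then $\T$ is the compression of a unitary group \cite[Theorem~I.8.1]{SNF}. The spectral theorem therefore gives $\alpha(m)\le\sup_{s\in\RR}\sum_j|u_j(is)|^2$, where $u_j$ is the rational function defining $U_j=u_j(A)$. We have $|u_j(is)|\le1$ for all $j$, and $|u_j(is)|\le\min\{S_j/|s|,|s|/S_{j-1}\}$ for $0<j<n$. Since $S_j\ge e^2S_{j-1}$, it follows that $\alpha(m)\lesssim1$.

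For general $K$ we adapt a parallelogram argument from the theory of conditional bases; compare \cite{GW}. For $0\le k<n$ we have $\|(I-P_k)U_j\|\lesssim S_j/S_k$ if $j\le k$, and $\|P_kU_j\|\lesssim S_k/S_{j-1}$ if $j>k$. Let $\sum_j\|x_j\|^2=1$ and put $x=\sum_{j\le k}U_jx_j$ and $y=\sum_{j>k}U_jx_j$. Then $\|P_k(x-y)-x\|\lesssim1$, so $\|x\|^2+\|y\|^2\le C_1(\|x-y\|^2+1)$ for some $C_1>1$ depending only on $K$. By the parallelogram law,
\[
\|x+y\|^2\le(2-C_1\inv)(\|x\|^2+\|y\|^2)+1.
\]
Splitting an interval of indices in the middle, we deduce that $\alpha(2m)\le(2-C_1\inv)\alpha(m)+1$. Since $\alpha(1)\lesssim1$, we get $\alpha(m)\lesssim m^\gamma$ with $\gamma=\log_2(2-C_1\inv)<1$.
\end{proof}

The extra factor cannot be dropped, and no exponent $\gamma<1$ works for all bounded semigroups. Our example uses a conditional basis of the kind introduced by Babenko. Such bases are a familiar source of counterexamples in semigroup theory; see \cite{BC}.

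\begin{thm}\label{thm:zero_sharp}
For every $\gamma\in(0,1)$ there is a bounded semigroup $\T$ on a Hilbert space, with bounded generator $A$ and $\sigma(A)\cap i\RR=\{0\}$, such that for $M(s)=\sup_{|r|\ge1/s}\|R(ir,A)\|$ and $p=1,2$ we have
\[
\limsup_{t\to\infty}\frac{\Mmax\inv(t)}{(\log^*t)^\gamma}\,\|T(t)AR(1,A)^p\|>0.
\]
\end{thm}

\begin{proof}
In this proof constants depend only on $\gamma$. Let $v(\theta)=c|\tan(\theta/2)|^\gamma$ on $(-\pi,\pi)$, normalised to have integral one, and consider the unit vectors $\psi_k(\theta)=e^{ik\theta}$ in $L^2(v)$. Since $v$ is an $A_2$ weight on the circle, the Fourier partial sum operators are uniformly bounded on $L^2(v)$; see \cite{HMW}. The usual bounds for the Dirichlet kernel give
\begin{equation}\label{eq:Dirichlet}
\Big\|\sum_{k=1}^n\psi_k\Big\|^2\lesssim n^{1-\gamma},\qquad\Big\|\sum_{k=1}^n(-1)^k\psi_k\Big\|^2\gtrsim n^{1+\gamma}.
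\end{equation}

Choose integers $N_k\equiv k\pmod2$ with $N_1=5$ and $e^{N_k}\le N_{k+1}\le e^{N_k}+2$. Let $m_k=\lfloor N_k^{1/2}\rfloor$, $Y_k=\CC^{m_k}$ and $u_k=m_k^{-1/2}(1,\dots,1)$. Let $D_k$ be the diagonal matrix with entries
\[
-\log N_k+i\pi(N_k+2l),\quad1\le l\le m_k,
\]
so that $\|D_k\|\le11N_k$. Let $G_n=D_1\oplus\dots\oplus D_n$ act on $Y_1\oplus\dots\oplus Y_n$, equipped with the Hilbert space norm
\[
\Big\|\sum_k(\lambda_ku_k+y_k)\Big\|^2=\Big\|\sum_k\lambda_k\psi_k\Big\|^2+\sum_k\|y_k\|^2,\quad\lambda_k\in\CC,\ y_k\in Y_k,\ y_k\perp u_k.
\]
This norm is Euclidean on each $Y_k$. The coordinate projections $\Pi_k$ and their partial sums are bounded uniformly in $k$ and $n$. In particular $\|G_n\|\lesssim N_n$.

Given $\tau>0$, let $j$ be the least index with $\tau N_j\ge1$. Then $\|e^{\tau D_k}-I\|\le11\tau N_k$ for $k<j$, and $\|e^{\tau D_k}\|\le e^{-N_{k-1}/N_j}$ for $k>j$. Summing over $k$ shows that $\|e^{\tau G_n}\|\lesssim1$. On the other hand $D_ke^{D_k}=(-1)^ki\pi I+O(N_k^{-1/2})$, so \eqref{eq:Dirichlet} gives $\|G_ne^{G_n}\|\gtrsim n^\gamma$ for large $n$.

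We turn to the resolvent. The eigenvalues of $D_k$ are spaced $2\pi$ apart, so $\|R(is,D_k)u_k\|^2\lesssim1/m_k$. By the definition of the norm it follows that
\[
\|R(is,D_k)\Pi_k\|\le\frac1{\log N_k}+CN_k^{-1/4},\quad s\in\RR.
\]
If $|s|\notin[N_k,22N_k]$, then the same norm is at most $C/(|s|+N_k)$. These intervals are disjoint. Hence $\|R(is,G_n)\|\lesssim1$ for all $s$, and there is a constant $C_0>22$, independent of $n$, such that
\begin{equation}\label{eq:Gn}
\|R(is,G_n)\|\le\frac1{\log(|s|/22)}+C|s|^{-1/4}\le\frac1{\log(|s|/C_0)},\quad|s|>C_0.
\end{equation}

Let $t_n=N_n^2$ and let $A$ be the orthogonal sum of the operators $t_n\inv G_n$, whose norms are $O(1/N_n)$. Then $A$ is bounded, it generates a bounded semigroup, and $\sigma(A)\cap i\RR=\{0\}$. Let $n$ be large, let $1\le s<t_n/C_0$ and let $|r|\ge1/s$. By \eqref{eq:Gn} the resolvent at $ir$ of the $n$th summand has norm at most $t_n/\log(t_n/(C_0s))$. The same bound holds for the other summands, because for the earlier ones the norm is $O(t_{n-1})$ and for the later ones it is at most $2s$. Thus $\Mmax(t_n/C_0)\le t_n$. Since
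\[
\|T(t_n)AR(1,A)^p\|\gtrsim\|T(t_n)A\|\gtrsim n^\gamma/t_n
\]
and $\log^*t_n\lesssim n$, the result follows.
\end{proof}

\section{Optimality of the constants}\label{sec:sharp}

We now show that \eqref{eq:sharp} cannot be improved. The shift on a bounded interval is known to attain Wei's bound up to a finite time \cite[Section~3]{HSV}. To deal with long times we insert a damped middle section. We then pass to a Yosida approximation, which confines the example to a band of frequencies.

Let $r\ge\pi/2$, $a=\pi/(4r)$, $0<\eta\le a$ and $\ell=1+\eta$. Let $\omega$ be the continuous function on $[0,\ell]$ which equals $e^{-r(\xi-a)}$ on $[a,\ell-a]$ and is constant on $[0,a]$ and on $[\ell-a,\ell]$. On $Y=L^2(0,\ell)$ consider the $C_0$-semigroup given by
\[
(U(\tau)y)(\xi)=\frac{\omega(\xi)}{\omega(\xi-\tau)}\,y(\xi-\tau)
\]
for $\xi>\tau$ and by zero otherwise, and let $G$ be its generator. Let $f$ and $g$ be the normalised indicator functions of $(0,\eta)$ and $(1,\ell)$. Then
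\begin{equation}\label{eq:U}
\|U(\tau)\|\le\min\{1,e^{\pi/2-r\tau}\},\qquad\langle U(\tau)f,g\rangle=e^{\pi/2-r\ell}\Big(1-\frac{|\tau-1|}\eta\Big)_+.
\end{equation}
For $u\in\{f,g\}$ we have $\langle U(\tau)u,u\rangle=(1-\tau/\eta)_+$, and therefore
\begin{equation}\label{eq:short}
\|U(\tau)u-u\|^2\le2\tau/\eta,\qquad\|U(\tau)^*u-u\|^2\le2\tau/\eta.
\end{equation}
For $\Lambda>0$ let $H=\Lambda^2R(\Lambda,G)-\Lambda$, so that $\|H\|\le2\Lambda$.

\begin{lem}\label{lem:block}
For $\tau\ge0$ we have $e^{\tau H}=\int U(\tau')\dd\nu_\tau(\tau')$, where $\nu_\tau$ is a probability measure on $\RR_+$ depending only on $\tau$ and $\Lambda$. Moreover,
\begin{equation}\label{eq:gain}
\langle e^Hf,g\rangle\ge e^{\pi/2-r-r\eta}\big(1-\eta\inv\sqrt{2/\Lambda}\big),
\end{equation}
and for $s\in\RR$ and $u\in\{f,g\}$ we have $is\notin\sigma(H)$ and
\begin{gather}
\|R(is,H)\|\le r\inv+\Lambda\inv,\label{eq:Hres}\\
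\max\{\|R(is,H)u\|,\|R(is,H)^*u\|\}\le\sqrt{2\eta}+\Lambda\inv.\label{eq:thin}
\end{gather}
\end{lem}

\begin{proof}
Expanding the exponential gives the first claim, with $\nu_\tau$ the law of a sum of independent exponential variables of mean $1/\Lambda$ whose number is Poisson with mean $\Lambda\tau$. The measure $\nu_1$ has mean $1$ and variance $2/\Lambda$, so \eqref{eq:gain} follows from \eqref{eq:U}.

For $\Rea\lambda\ge0$, the kernel of the integral operator $R(\lambda,G)$ is dominated by the kernel $k$ which equals $\omega(\xi)/\omega(\xi')\le1$ for $\xi'<\xi$ and vanishes otherwise. Since $\|u\|_{L^1}=\sqrt\eta$, both $R(\lambda,G)u$ and $R(\lambda,G)^*u$ have norm at most $\sqrt{2\eta}$. Let $\chi$ be given by \eqref{eq:chi} with $\rho=r$ and $t=\ell$. Then $\chi\in C^1[0,\ell]$, $\chi(0)=\chi'(\ell)=0$, both $\chi$ and $\chi'$ are positive on $(0,\ell)$, and $(\omega^2\chi')'=-r^2\omega^2\chi$. Hence
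\[
\int_0^\ell k(\xi,\xi')(\omega\chi')(\xi')\dd\xi'=(\omega\chi)(\xi),\qquad\int_0^\ell k(\xi,\xi')(\omega\chi)(\xi)\dd\xi=\frac{(\omega\chi')(\xi')}{r^2},
\]
and Schur's test gives $\|R(\lambda,G)\|\le1/r$. It remains to use the identity
\[
R(is,H)=\frac1{\Lambda+is}+\frac{\Lambda^2}{(\Lambda+is)^2}R\Big(\frac{is\Lambda}{\Lambda+is},G\Big),
\]
in which the last resolvent is taken at a point of the closed right half-plane.
\end{proof}

\begin{thm}\label{thm:contr}
Let $M\colon\RR_+\to(0,\infty)$ be continuous, non-decreasing and unbounded. Then there is a contraction semigroup on a Hilbert space whose generator satisfies $\sigma(A)\cap i\RR=\emptyset$ and \eqref{eq:res}, and for which
\[
\limsup_{t\to\infty}\Ms\inv(t)\|T(t)A\inv\|=1.
\]
If $\log s=O(M(s))$, one can achieve $\|T(t)A\inv\|\sim1/\Ms\inv(t)$.
\end{thm}

\begin{proof}
We use the notation of Lemma~\ref{lem:critical}. Let $t$ run through an unbounded countable set $\mathcal T$ along which $\beta=\beta(t)\to0$ as $t\to\infty$. If $\log s=O(M(s))$ we take all large rationals. Put
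\[
r_0=\frac t{M(S)}\ge\frac\pi2,\qquad\Lambda=\beta^{-1/2}r_0^2=\beta^{1/2}St,\qquad\eta=\frac{\beta^{1/8}}{r_0},\qquad\frac1r=\frac1{r_0}-\frac1\Lambda.
\]
Then $r-r_0\to0$, $r\eta\to0$, $\eta\sqrt\Lambda\to\infty$ and $\Lambda/t=o(S)$. After discarding a bounded part of $\mathcal T$ we may form the corresponding operator $H$ and set
\[
A_t=i\big(S+2\Lambda/t+1/M(0)\big)+t\inv H.
\]
For $|s|\le S$ a Neumann series gives $\|R(is,A_t)\|\le M(0)$. For all $s$, \eqref{eq:Hres} gives $\|R(is,A_t)\|\le t/r_0=M(S)$. Hence $A=\bigoplus_{t\in\mathcal T}A_t$ satisfies \eqref{eq:res}, and it generates a contraction semigroup. By \eqref{eq:gain} and \eqref{eq:critical}, as $t\to\infty$ in $\mathcal T$,
\[
\|T(t)A\inv\|\ge\frac{\|e^H\|}{\|A_t\|}\ge(1-o(1))\frac{e^{\pi/2-r_0}}S=\frac{1-o(1)}{\Ms\inv(t)}.
\]
Theorem~\ref{thm:inf} provides the reverse inequality. The last assertion follows because $t\mapsto\Ms\inv(t)\|T(t)A\inv\|$ is continuous.
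\end{proof}

For constant $M$ the estimates in \cite{HS21} involve only the factor $K^2$. The larger factor $K^4$ in \eqref{eq:sharp} is nevertheless needed, because many frequencies with very different rates of damping may be critical at the same time.

\begin{thm}\label{thm:K4}
For every $K\ge1$ there is a $C_0$-semigroup on a Hilbert space with $\sup_{t\ge0}\|T(t)\|=K$ and $\sigma(A)\cap i\RR=\emptyset$ such that $M(s)=\sup_{|r|\le s}\|R(ir,A)\|$ is unbounded and
\[
\limsup_{t\to\infty}\Mmax\inv(t)\|T(t)A\inv\|=e^{\pi/2}K^4.
\]
\end{thm}

\begin{proof}
Let $1\le\kappa<K$, or $\kappa=1$ if $K=1$. Given orthonormal vectors $f,g$, let $J(f,g)$ be the operator which multiplies $f$ by $\kappa$ and $g$ by $\kappa\inv$ and fixes $\{f,g\}^\perp$. For $J=J(f,g)$ and any bounded operator $W$ we have
\begin{equation}\label{eq:J}
\langle Wf,g\rangle=0\quad\Longrightarrow\quad\|J\inv WJ\|\le\kappa\|W\|.
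\end{equation}
Indeed, if $y=\lambda f+y'$ with $y'\perp f$, then $Jy'\perp f$ and $\|Jy'\|\le\|y'\|$, so
\[
\|J\inv WJy\|^2\le\|WJy\|^2+(\kappa^2-1)|\langle WJy',g\rangle|^2\le\kappa^2\|W\|^2\|y\|^2.
\]

Let $\theta>0$ be small. Constants in $O(\theta)$ will depend only on $K$. Put $N=\lceil\theta^{-2}\rceil$, $c=\pi/2+4\log K$ and
\[
r_1=2c,\qquad\eta_k=\theta^2r_k^{-4},\qquad r_{k+1}=\frac c{\theta^2\eta_k},\qquad\Lambda=(\theta\eta_N)^{-2}.
\]
For $1\le k\le N$ let $Y_k,U_k,H_k,f_k,g_k$ be constructed as above from $r_k,\eta_k,\Lambda$. In $\bigoplus_kY_k$ let $f=N^{-1/2}\sum_kf_k$ and $g=N^{-1/2}\sum_kg_k$, and put
\[
J_k=J(f_k,g_k),\qquad J=J(f,g),\qquad Q=\Big(\bigoplus_kJ_k\Big)J.
\]
For large $S$ choose $S_k\in2\pi\ZZ$ with $|S_k-Se^{-r_k}|\le\pi$, and define
\[
A_S=Q\inv\Big(\bigoplus_k(iS_k+H_k)\Big)Q.
\]

We first show that $\|e^{\tau A_S}\|\le K$ for all $\tau\ge0$ if $\theta$ is small enough. This is clear for $K=1$. For $K>1$, let $W_k=J_k\inv U_k(\tau)J_k$ and $W=\bigoplus_k\zeta_kW_k$, where $|\zeta_k|=1$. By Lemma~\ref{lem:block} it suffices to prove that $\|J\inv WJ\|\le\kappa+O(\theta)$ for all $\tau$ and all $\zeta_k$. If $\tau\ge c/r_k$, then $\|W_k\|\le K^{-2}$ by \eqref{eq:U}. This settles the case $\tau\ge1/2$. If $\tau\le c/r_{k+1}=\theta^2\eta_k$, then by \eqref{eq:short} the operators $U_k(\tau)$ and $J_k$ commute up to $O(\theta)$, so $\|W_k\|\le1+O(\theta)$. Thus $\|W_k\|\le1+O(\theta)$ for all $k$ except at most one. Let $\Pi$ be the orthogonal projection onto the exceptional summand, or $\Pi=0$ if there is none. Since $\|\Pi f\|,\|\Pi g\|\le\theta$, the operators $J^{\pm1}\Pi$ and $\Pi J^{\pm1}$ differ from $\Pi$ by $O(\theta)$. With $W'=W(I-\Pi)$ we therefore have
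\[
J\inv WJ=\Pi W\Pi+(I-\Pi)J\inv W'J(I-\Pi)+O(\theta).
\]
For $\tau<1/2$, \eqref{eq:U} gives $\langle U_k(\tau)f_k,g_k\rangle=0$ for all $k$, and hence also $\langle W'f,g\rangle=0$. By \eqref{eq:J}, each of the two orthogonal blocks on the right has norm at most $\kappa+O(\theta)$, as required.

Next, $Qf=\kappa^2f$ and $(Q\inv)^*g=\kappa^2g$. By \eqref{eq:gain},
\begin{equation}\label{eq:K4gain}
\lim_{S\to\infty}S\,|\langle e^{A_S}A_S\inv f,g\rangle|=\frac{\kappa^4}N\sum_{k=1}^Ne^{r_k}\langle e^{H_k}f_k,g_k\rangle\ge e^{\pi/2}\kappa^4-O(\theta).
\end{equation}

We now estimate $d_S(s)=\|R(is,A_S)\|\inv$ for fixed $\theta$ and large $S$. The $k$th summand contributes $O(S^{-1/2})$ to the resolvent unless $|s-S_k|\le S^{1/2}$. This happens for at most one $k$, and in that case $\log(S/s)=r_k+o(1)$ as $S\to\infty$. The span of all the $f_j$ and $g_j$ reduces $Q$, and $Q$ is the identity on its orthogonal complement. By \eqref{eq:Hres} and \eqref{eq:thin}, the contribution of the $k$th summand is therefore always at most $r_k\inv+O(\theta)r_k^{-2}$. Hence for small $\theta$ and large $S$ we have $d_S\ge1$ and
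\begin{equation}\label{eq:dS}
d_S(s)\ge\log\frac S{|s|}-C\theta\quad(|s|\ge1),\qquad d_S(s)\ge c_\theta S\quad(|s|\le c_\theta S),
\end{equation}
where $c_\theta>0$ does not depend on $S$.

Finally, take $\kappa_n\to K$ and correspondingly small $\theta_n\to0$. Let $t_0=1$, and choose $t_n$ successively so large that the above estimates apply with $S=t_n^2$ and that $\min\{c_{\theta_n}t_n,\,t_n/\log t_n\}\ge t_{n-1}$. Let $A$ be the orthogonal sum of the resulting operators $t_n\inv A_{t_n^2}$. It generates a semigroup bounded by $K$. The resolvent of the $m$th summand has norm at most $t_m$ on $i\RR$, and at most $1$ on $i[-t_{m-1},t_{m-1}]$. Thus $\sigma(A)\cap i\RR=\emptyset$. These bounds, together with \eqref{eq:dS} for the $n$th summand, give
\[
\frac{t_n}{M(s)}\ge\log\frac{t_n}s-C\theta_n,\quad1\le s\le t_n.
\]
Hence $\Mmax\inv(t_n)\ge e^{-C\theta_n}t_n$, while \eqref{eq:K4gain} gives $t_n\|T(t_n)A\inv\|\ge e^{\pi/2}K^4-o(1)$. In particular the decay is not exponential, so $M$ is unbounded by \eqref{eq:main}. Now \eqref{eq:sharp} shows that the upper limit equals $e^{\pi/2}K^4$ and that $\sup_{t\ge0}\|T(t)\|=K$.
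\end{proof}

Together, Theorems~\ref{thm:inf}, \ref{thm:contr} and~\ref{thm:K4} prove Theorem~\ref{thm:intro}.

\begin{rem}
We have not determined whether the upper limit in Theorem~\ref{thm:contr} can be made a limit when $\log s=O(M(s))$ fails, nor how the best exponent in Theorem~\ref{thm:zero} depends on $K$.
\end{rem}

\section{Application to viscoelastic boundary damping}\label{sec:wave}

A particular semigroup may decay faster than \eqref{eq:main} predicts. When the resolvent growth is caused by the spectrum, however, there is a lower bound of the same form. We illustrate this with the model
\begin{equation}\label{eq:wave}
u_{tt}=u_{\xi\xi}\quad\text{on }(0,1),\qquad\partial_nu+k*u_t=0\quad\text{on }\{0,1\},
\end{equation}
studied in \cite{Sta} and \cite[Section~5]{RSS}. The convolution is in time, and $k(t)=\int e^{-\tau t}\dd\nu(\tau)$, $t>0$, is non-zero and integrable. We assume that the positive Radon measure $\nu$ vanishes near $0$, and we extend $k$ by zero to $\RR$.

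Equation \eqref{eq:wave} defines a contraction semigroup $\T$ on a Hilbert space whose squared norm is the energy. The function $M(s)=1/\Rea\F k(s)$, $s\ge0$, is continuous, non-decreasing and unbounded. By a result of Stahn \cite{Sta}, stated as \cite[Theorem~5.1]{RSS}, we have $\sigma(A)\cap i\RR=\emptyset$ and
\begin{equation}\label{eq:Stahn}
c_0M(s)\le\sup_{|r|\le s}\frac1{\dist(ir,\sigma(A))}\le\sup_{|r|\le s}\|R(ir,A)\|\le C_0M(s),\quad s\ge0,
\end{equation}
for some $c_0,C_0>0$. Upper and lower decay estimates of the same form are obtained in \cite[Section~5]{RSS} when $M$ has positive increase. We can now give such estimates for every kernel as above.

\begin{thm}
There are constants $c,C>0$, depending on $k$, such that
\[
\frac c{\Mmax\inv(t/c_0)}\le\|T(t)A\inv\|\le\frac C{\Mmax\inv(t/C_0)},\quad t\ge0.
\]
\end{thm}

\begin{proof}
The upper bound is Theorem~\ref{thm:inf} applied to $C_0M$. For the lower bound let $s\ge1$. By \eqref{eq:Stahn} there exist $\lambda\in\sigma(A)$ and $r\in[-s,s]$ with $|\lambda-ir|\le1/(c_0M(s))$. The spectral inclusion theorem for the Hille--Phillips calculus \cite[Theorem~16.3.5]{HP} shows that $e^{\lambda t}/\lambda\in\sigma(T(t)A\inv)$. Hence
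\[
\|T(t)A\inv\|\ge\frac{e^{t\Rea\lambda}}{|\lambda|}\ge\frac{c_0M(1)}{1+c_0M(1)}\cdot\frac{e^{-t/(c_0M(s))}}s.
\]
We conclude by taking the supremum over $s\ge1$ and using \eqref{eq:sup}.
\end{proof}

\end{document}
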